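# The smooth closing lemma for Hamiltonian flows in dimension four and nonsingular conservative flows in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a $C^\infty$-generic closed hypersurface in $\mathbb R^4$, or in any symplectic four-manifold with rational symplectic class, has dense and equidistributed closed characteristics. No contact-type or stability assumption is made. The same holds for the periodic orbits of a $C^\infty$-generic nowhere vanishing volume-preserving vector field on any closed oriented three-manifold. We also prove the almost existence theorem for all rational symplectic four-manifolds.

## 1. Introduction

Let $Y$ be a closed connected oriented three-manifold. A *Hamiltonian structure* on $Y$ is a nowhere vanishing closed 2-form $\omega$. Examples are the restriction of a symplectic form to a hypersurface, and $\iota_X\mathrm{vol}$ for a nowhere vanishing volume-preserving vector field $X$. We call $\omega$ *rational* if $[\omega]$ is a real multiple of a rational class; exact forms are rational. A *framing* is a 1-form $\lambda$ with $\lambda\wedge\omega>0$.

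*Closed characteristics* are closed leaves of $\ker\omega$, oriented so that framings are positive on them. A *characteristic current* is a finite combination $\Gamma=\sum w_j\Gamma_j$ of closed characteristics with weights $w_j>0$. It acts on 1-forms by integration. The closed characteristics are *equidistributed* if there are characteristic currents $\Gamma^{(n)}$ with $\Gamma^{(n)}(\beta)\to\int_Y\beta\wedge\omega$ for every 1-form $\beta$. This implies that their union is dense.

### Previous results

The smooth closing lemma is the subject of Smale's tenth problem [Sm]. In the conservative setting the following was known.

- Pugh and Robinson [PR] proved the closing lemma for $C^1$-small perturbations of the vector field. Herman [He] showed that the $C^\infty$ Hamiltonian version fails for certain irrational symplectic forms on $T^4$.
- Irie [I1, I2] proved $C^\infty$-generic density and equidistribution for three-dimensional Reeb flows.
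- For area-preserving surface maps, generic density is due to Asaoka–Irie [AI] in the Hamiltonian case, and to Cristofaro-Gardiner–Prasad–Zhang [CPZ] and Edtmair–Hutchings [EH] in general. Equidistribution is due to Prasad [P1].
- Fish and Hofer [FH, Def. 1.10] formulated the $C^\infty$-closing property for arbitrary hypersurfaces. The strongest result I know towards it is by Cardona, Edtmair and Prasad [CEP]. They show that a rational *stable* hypersurface can be $C^\infty$-approximated by hypersurfaces with equidistributed closed characteristics. They prove a similar statement for *geodesible* volume-preserving fields.
- For a generic Hamiltonian on $\mathbb R^4$, Prasad [P2] proved that almost every compact regular level has infinitely many closed orbits.

### New results

We remove the stability and geodesibility assumptions.

**Theorem 1 (closing lemma).** *Let $\omega$ be a rational Hamiltonian structure on $Y$. Let $\beta_0,\dots,\beta_k$ be 1-forms, with $\beta_0$ a framing, and let $\varepsilon>0$. Then there are numbers $|x_i|<\varepsilon$ and a characteristic current $\Gamma$ of the Hamiltonian structure $\omega+\sum x_i\,d\beta_i$ such that*
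$$\Big|\Gamma(\beta_i)-\int_Y\beta_i\wedge\omega\Big|<\varepsilon\qquad(0\le i\le k).$$

**Theorem 2 (generic density and equidistribution).** *Let $(W,\Omega)$ be a symplectic four-manifold.*

*(a) Among the closed connected cooriented hypersurfaces of $W$ on which $\Omega$ is rational, a $C^\infty$-residual set have equidistributed closed characteristics.*

*(b) Suppose $[\Omega]$ is a real multiple of a rational class. For a residual set of $H\in C^\infty(W)$, the closure of the set of periodic points contains every compact regular component of every level of $H$. If $W$ is closed, periodic orbits are generically dense in $W$.*

*(c) Fix a volume form on $Y$. A $C^\infty$-residual set of nowhere vanishing volume-preserving vector fields have equidistributed, hence dense, periodic orbits.*

Part (a) gives the Fish–Hofer closing property for all closed hypersurfaces in $\mathbb R^4$. By Herman's example, rationality cannot be dropped in (a) or (b).

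**Theorem 3 (almost existence).** *Let $\omega_t=\omega_0+d\gamma_t$ be a smooth family of rational Hamiltonian structures with $\dot\gamma_t\wedge\omega_t$ nowhere zero. Then $\omega_t$ has a closed characteristic for almost every $t$. In particular, for any Hamiltonian on a manifold as in Theorem 2(b), almost every nonempty compact regular level carries a periodic orbit.*

For $\mathbb R^{2n}$ the last statement is due to Hofer–Zehnder [HZ] and Struwe [St]. Its known extensions need further hypotheses on the ambient manifold or the Hamiltonian; see [FH, P2]. Theorem 3 contains Taubes's three-dimensional Weinstein conjecture [T1] as the case $\omega_t=e^td\lambda$.

We do not treat volume-preserving fields with zeros.

### Method

Our argument parallels the mechanism behind the filtered cobordism maps of Hutchings and Taubes [HT]. When the Seiberg–Witten equations are perturbed by a large multiple $r$ of an exact symplectic form, Stokes' theorem and the positivity of the curvature make the action monotone across the cobordism. We use an infinitesimal analogue, in the collar $\omega+d(s\lambda)$, whose ends need not be of contact type. The $s$-derivative of the action then controls the total curvature.

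There are two further ingredients. First, we move through the collar as $r$ grows, at the integrable speed $r^{-9/8}$. This absorbs the Chern–Simons error term, whose control in [T1] uses the contact condition. Second, we add to the action a nonlinear bump, supported on connections whose curvature is nearly equidistributed. The min-max value detects the bump, so some solution lies in its support. Such solutions have bounded total curvature and converge to closed characteristics.

The estimates of §2 adapt those of Taubes [T1, T2]. Comparing min-max values with reducible solutions follows [CHR, Su, CPZ], and deducing a closing lemma from such asymptotics is Irie's idea. In place of Floer homology we use finite-dimensional approximation (compare [M]) and Viterbo's min-max [V].

## 2. Estimates for the Seiberg–Witten equations

Fix a Hamiltonian structure $\omega$ and a framing $\lambda$. Choose a metric with $|\omega|=1$ and $*\omega=\lambda$. Write $\omega=\omega_h+d\alpha$ with $\omega_h$ harmonic and $\alpha$ coexact, and put $\mathcal H=\int\alpha\wedge d\alpha$. In §§2–4 we assume:

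$$[\omega]/2\pi\text{ is integral, and }\mathcal H>0\text{ if }\omega\text{ is exact.}\tag{1}$$

Unlabelled norms $\|\cdot\|$ are $L^2$ norms.

### Conventions

Fix a spin structure. Let $\sigma$ be Clifford multiplication by 1-forms, normalized to be Hermitian with $\sigma(e^1)\sigma(e^2)=i\sigma(e^3)$ in oriented orthonormal frames. For an integer $N\ge1$, twist the spinor bundle by a Hermitian line bundle with a connection of curvature $-iN\omega$. Call the resulting connection $\nabla_0$. For a real 1-form $a$ put
$$\nabla_a=\nabla_0-ia,\qquad B=B_a=N\omega+da,\qquad D_a=-i\sum\sigma(e^j)\nabla_{a,e_j}=D_0-\sigma(a),$$
$$\ell(a)=\int a\wedge\omega,\qquad cs(a)=\tfrac12\int a\wedge da+N\ell(a).$$
The Weitzenböck formula reads $D_a^2=\nabla_a^*\nabla_a+\frac14\mathrm{scal}-\sigma(*B)$.

Define a real 1-form $q(\psi)$ by $\langle q(\psi),\beta\rangle=\langle\sigma(\beta)\psi,\psi\rangle$. Then $|q(\psi)|=|\psi|^2$ and $\sigma(q(\psi))\psi=|\psi|^2\psi$. If $\psi$ is an eigenspinor of $D_a$, then $d^*q(\psi)=0$.

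For a closed 2-form $\omega'$ and $r\ge1$ we consider the equations
$$*B=r*\omega'-q(\psi),\qquad D_a\psi=\mu\psi,\qquad \mu\in[-1,1].\tag{2}$$
They imply
$$\nabla_a^*\nabla_a\psi+|\psi|^2\psi-r\sigma(*\omega')\psi=(\mu^2-\tfrac14\mathrm{scal})\psi.\tag{3}$$
Constants in this section are independent of $N$, $r$ and the solution.

**Lemma 4.** *Suppose $\rho\ge1$ and $\|r\omega'\|_{C^j}\le C_j\rho$ for all $j$. Then solutions of (2) satisfy $|\psi|^2\le C\rho$, $|\nabla_a\psi|\le C\rho$ and $|\nabla^jB|\le C'_j\rho^{1+j/2}$ for all $j\ge0$.*

*Proof.* The first bound is the maximum principle applied to (3), and it gives $|B|\le C\rho$. Multiply the metric by $\rho$ and $\psi$ by $\rho^{-1/2}$. The equations keep their form, with bounded spinor, bounded curvature and $C^\infty$-bounded data. Elliptic bootstrapping in a Coulomb gauge, on balls of fixed radius, bounds all derivatives. Now scale back. ∎

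For $x\in\mathbb R$, let $\mathrm{sf}(a,x)$ be the net number of eigenvalues of $D_{\tau a}-\tau x$ that pass from $[0,\infty)$ to $(-\infty,0)$ as $\tau$ goes from $0$ to $1$. Dirac eigenvalues are counted with complex multiplicity. The next lemma is a version of the eta invariant estimate in [CS].

**Lemma 5.** *Suppose $\rho\ge N$, $|\nabla^jB_a|\le C_j\rho^{1+j/2}$ for all $j\ge 0$, and $|x|\le C\rho^{1/2}$. Then*
$$\big|\mathrm{sf}(a,x)-cs(a)/4\pi^2\big|\le C'\rho^{3/2}.$$

*Proof.* Put $\xi=\frac12(\eta+\dim\ker)$, where $\eta$ is the eta invariant. The Atiyah–Patodi–Singer formula [APS] is
$$\mathrm{sf}(a,0)=cs(a)/4\pi^2+\xi(D_0)-\xi(D_a).$$
(To check the sign, note that the smooth part of the variation of $\xi$ is $\lim_{\tau\to0}\sqrt{\tau/\pi}\,\mathrm{Tr}\,\sigma(\dot a)e^{-\tau D_a^2}=\frac1{4\pi^2}\int\dot a\wedge B_a$.)

Multiply the metric by $\rho$. The manifold and both connections now have uniformly bounded geometry, and the volume is $O(\rho^{3/2})$. Let $D$ be either rescaled Dirac operator. Its heat kernel expansion is uniform for times $\tau\le1$. Hence $\mathrm{Tr}\,e^{-D^2}\le C\rho^{3/2}$. This bounds the number of eigenvalues of $D_a$ in $[-|x|,|x|]$, and therefore bounds $|\mathrm{sf}(a,x)-\mathrm{sf}(a,0)|$. It also bounds both kernels.

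By Bismut–Freed [BF, Thm. 2.4], the singular coefficients in the expansion of the pointwise trace of $De^{-\tau D^2}$ vanish, so that trace is $O(\tau^{1/2})$. Therefore
$$\eta(D)=\frac1{\sqrt\pi}\int_0^1\tau^{-1/2}\,\mathrm{Tr}(De^{-\tau D^2})\,d\tau+\sum_{z\in\operatorname{spec}D}\operatorname{sign}(z)\operatorname{erfc}|z|=O(\rho^{3/2}).\qquad∎$$

For the rest of this section, assume that $\omega'$ lies in a fixed $C^\infty$-bounded set and that $|\omega'-\omega|\le\frac12$. Put $u=*\omega'/|\omega'|$. The dual unit vector field $v$ spans $\ker\omega'$. Decompose $\psi=\psi_++\psi_-$ into the $\pm1$ eigenspaces of $\sigma(u)$. Then
$$*B=bu-q^\perp,\qquad b=r|\omega'|-|\psi_+|^2+|\psi_-|^2,\qquad|q^\perp|=2|\psi_+||\psi_-|.$$
Define the *mass* $M=1+\int|B|$.

**Lemma 6.** *Solutions of (2) satisfy*
$$b\ge-C,\qquad\|\nabla_a\psi\|^2\le CrM,\qquad\|q^\perp\|^2\le CM,\qquad M\le4\int\lambda\wedge B+C.$$

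*Proof.* Put $f=|\psi|^2-r|\omega'|$. By (3), $\frac12d^*df\le|\psi|^2(C-f)+Cr$. At a positive maximum of $f$ we have $|\psi|^2\ge r/2$, so $f\le C$. Thus $b\ge-C$.

The Weitzenböck formula gives $\|\nabla_a\psi\|^2\le\int|B||\psi|^2+C\|\psi\|^2\le CrM$.

The commutator of $\nabla_a^*\nabla_a$ with the projection $\psi\mapsto\psi_-$ is first order in $\nabla_a$, with bounded coefficients. Projecting (3) and pairing with $\psi_-$ therefore gives
$$\tfrac r2\|\psi_-\|^2\le C(\|\nabla_a\psi\|+\|\psi\|)\|\psi_-\|.$$
Hence $\|\psi_-\|^2\le CM/r$, which gives the third bound.

Finally $\langle u,\lambda\rangle\ge\frac12$, so $\int\lambda\wedge B\ge\frac12\int|b|-C\sqrt M\ge\frac12M-C'\sqrt M\ge\frac14M-C''$. ∎

**Lemma 7.** *Consider solutions of (2) with $r_n\to\infty$, $\omega_n'\to\omega_\infty$ in $C^\infty$, and masses $M_n\to M_\infty<\infty$. After passing to a subsequence, there is a characteristic current $\Gamma$ of $\omega_\infty$, possibly zero, such that for all 1-forms $\beta$*
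$$\Big|\lim_n\int\beta\wedge B_n-\Gamma(\beta)\Big|\le C\sqrt{M_\infty}\,\|\beta\|_{C^1}.$$
*The constant $C$ does not depend on $M_\infty$.*

*Proof.* Pass to a subsequence with the following properties. The measures $b_n\,d\mathrm{vol}$ converge weakly to a measure $\mathfrak m\ge-C\,d\mathrm{vol}$. The forms $q_n^\perp$ converge weakly in $L^2$ to some $q_\infty$. The sets $Z_n=\{|\psi_{n,+}|^2\le r_n/8\}$ converge in the Hausdorff sense to a compact set $Z$, possibly empty. With $v$ now the unit field of $\omega_\infty$,
$$T(\beta):=\lim_n\int\beta\wedge B_n=\int\beta(v)\,d\mathfrak m-\int\langle\beta,q_\infty\rangle,$$
and $T$ vanishes on exact forms.

*Step 1: $Z$ has finite length.* Let $x\in Z_n$. By Lemma 4, $b_n\ge r_n/4$ on a ball about $x$ of radius $\varrho=C^{-1}r_n^{-1/2}$. Take flow-box coordinates $(\tau,z)$ centred at $x$ with $v_n=\partial_\tau$, and set
$$f=\tau(\varrho^2+\tau^2+|z|^2)^{-1/2}.$$
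Then $|f|\le1$, $|df|\le C/\mathrm{dist}(x,\cdot)$ and $v_nf\ge0$. On the ball of radius $\varrho$ we have $v_nf\ge(C\varrho)^{-1}$.

For small $l\ge2\varrho$, let $g$ be a cutoff function equal to $1$ on the ball of radius $l/2$, supported in the ball $U(x,l)$ of radius $l$, with $|dg|\le C/l$. Then $\|d(gf)\|^2\le Cl$, and
$$0=\int d(gf)\wedge B_n\ \ge\ C^{-1}-Cl^2-\frac Cl\int_{U(x,l)}|b_n|-C\sqrt{lM_n}.$$
The first two terms bound $\int b_n\,g\,v_nf$ from below, using $b_n\ge-C$. So there is $l_0>0$, depending on $M_\infty$, such that $\int_{U(x,l)}|b_n|\ge l/C$ whenever $2\varrho\le l\le l_0$.

Taking a maximal $2l$-separated subset of $Z_n$ and letting $n\to\infty$, we see that $Z$ is covered by $CM_\infty/l$ balls of radius $3l$. Thus $Z$ has finite one-dimensional Hausdorff measure, and its $l$-neighbourhood has volume $O(l^2)$.

A standard cutoff function between distances $l$ and $2l$ from $Z$ therefore has bounded Dirichlet energy. Average these cutoffs over the dyadic scales $l=2^{-i-1},\dots,2^{-2i}$, whose gradients have disjoint supports. We get smooth functions $0\le g_i\le1$, equal to $1$ near $Z$, with $g_i\to1_Z$ pointwise and $\|dg_i\|\to0$.

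*Step 2: the current off $Z$.* The $+1$ eigenbundle of $\sigma(u_n)$, with its projected connection $\nabla^+$, has curvature $-i(B_n+B_n')$ with $|B_n'|\le C$. Off $Z_n$, the form $j_n=\operatorname{Im}(\nabla^+\psi_{n,+}/\psi_{n,+})$ satisfies $dj_n=-(B_n+B'_n)$. By Lemma 6, its $L^2$ norm on $Y\setminus Z_n$ is at most $C\sqrt{M_n}$. Integrating by parts gives
$$|T(\beta)|\le C\sqrt{M_\infty}\,(\|d\beta\|+\|\beta\|)\quad\text{if }\operatorname{supp}\beta\cap Z=\emptyset.\tag{4}$$

*Step 3: the current on $Z$.* Since $Z$ has zero volume, $\mathfrak m|_Z\ge0$ and $T(g_i\beta)\to\Gamma(\beta):=\int_Z\beta(v)\,d\mathfrak m$. For any smooth function $f$, (4) gives $T(g_i\,df)=-T(f\,dg_i)\to0$. So $\mathfrak m|_Z$ is invariant under the flow of $v$. Its support is an invariant set of finite length, hence a finite union of closed orbits. Thus $\Gamma$ is a characteristic current. To finish, apply (4) to $(1-g_i)\beta$ and let $i\to\infty$. ∎

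## 3. A min-max construction

### The functional

From now on $a$ is coclosed. Write $a=\theta+a'$ with $\theta$ harmonic and $a'$ coexact. Let $\beta_0=\lambda,\beta_1,\dots,\beta_k$ be fixed 1-forms. Put $e_i(a)=\int\beta_i\wedge da$ and $e=(e_0,\dots,e_k)$. We use one of two perturbations:

- **(I)** $P_t(a)=tN\chi(e(a)/N)$, for a fixed $\chi\in C_c^\infty(\mathbb R^{k+1},[0,1])$;
- **(II)** $P_t(a)=\int\gamma_t\wedge da$, for a fixed smooth family of 1-forms with $\gamma_0=0$.

In both cases $|P_t(0)|\le|t|N$, and the Hessian of $P_t$ has rank at most $k+1$. The $L^2$ gradient of $P_t$ is $*d\gamma_t(a)$, where $\gamma_t(a)=t\sum\partial_i\chi(e(a)/N)\beta_i$ in case (I) and $\gamma_t(a)=\gamma_t$ in case (II). We have $\|\gamma_t(a)\|_{C^j}\le C_j|t|$.

Fix a smooth nonincreasing function $h$ with $h=1$ on $(-\infty,-1]$ and $h=0$ on $[1,\infty)$. Fix $\delta>0$. The parameter $p=(r,s,t,K)$ ranges over a box
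$$\mathcal B=[r_0,R]\times[-t_0,t_0]^2\times[0,K_*],\qquad r_0\ge1,\quad t_0\le\tfrac12.$$
Define
$$G_p(a)=\ell(a)-\frac{cs(a)}r+se_0(a)+P_t(a)-(1-s)\delta\|\theta\|^2,$$
$$F_p(a,\mu)=G_p(a)-(1-s)Kh(\mu).$$
The gradient of $G_p$ is $*\omega'-*B/r$, where
$$\omega'=\omega+d\big(s\lambda+\gamma_t(a)\big)-2(1-s)\delta*\theta.\tag{5}$$
With $V=\delta\|\theta\|^2+Kh(\mu)\ge0$, we have
$$\partial_rF=cs(a)/r^2,\qquad\partial_sF=e_0(a)+V,\qquad\partial_KF\le0.\tag{6}$$

A *solution at $p$* is a triple $(a,\psi,\mu)$ that satisfies (2), with $\omega'$ given by (5), and
$$\|\psi\|^2=-r(1-s)Kh'(\mu).$$
In particular, $\psi=0$ if $\mu=\pm1$ or $K=0$. For a solution put
$$y=\delta\|\theta\|,\qquad\rho=\max(r,N)(1+y).$$
Lemmas 4 and 5 apply with this $\rho$.

**Constants $C$ may depend on the fixed geometric data, including $\chi$ or $\gamma_t$. They do not depend on $N$, $\delta$, $t_0$, $R$, $K_*$ or $p$.**

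**Proposition 8.** *There is a Lipschitz function $c:\mathcal B\to\mathbb R$, and for each $p$ a nonempty set of solutions at $p$, called selected, with the following properties.*

*(i) Every selected solution has $F_p=c(p)$ and satisfies*
$$\mu>-1\ \Rightarrow\ cs(a)\le C\rho^{3/2},\qquad\quad\mu<1\ \Rightarrow\ cs(a)\ge-C\rho^{3/2}.\tag{7}$$

*(ii) Let $p(\tau)$ be a smooth path in $\mathcal B$. For almost every $\tau$ there are selected solutions $x^\pm$ at $p(\tau)$ with*
$$\partial_\tau F_{p(\tau)}(x^-)\le\frac d{d\tau}c(p(\tau))\le\partial_\tau F_{p(\tau)}(x^+).$$

We will twice use the following consequence of Fatou's lemma. If uniformly Lipschitz functions $c_n$ on an interval converge uniformly to $c$, then
$$\liminf c_n'\le c'\le\limsup c_n'\quad\text{almost everywhere}.\tag{8}$$

*Proof.* **Step 1: finite-dimensional min-max.** Let $X$ be a Euclidean space, let $\mathcal Z=X\times\mathbb{CP}^l$, and fix $0\le j\le l$. Consider smooth functions $f$ on $\mathcal Z$ such that $\nabla_X(f-Q)$ is bounded for some nondegenerate quadratic form $Q$ on $X$. They satisfy the Palais–Smale condition and have compact critical set. In smooth families $(f_\tau,Q_\tau)$ we require this bound to be uniform, and $|\partial_\tau f_\tau|\le C_f(1+|a|^2)$ for $a\in X$.

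Let $g$ be a compactly supported cutoff function equal to $1$ on a large compact set. The vector field
$$-(1-g)\,\partial_\tau f_\tau\,\frac{\nabla_Xf_\tau}{|\nabla_Xf_\tau|^2}$$
has linear growth, so it generates an isotopy $\phi_\tau$. It satisfies $|\partial_\tau(f_\tau\circ\phi_\tau)|\le\sup|g\,\partial_\tau f_\tau|$.

Put $\nu=\operatorname{ind}Q+2j$. Applying this isotopy to the segment from $Q$ to $f$ shows that, for large $T$,
$$H_\nu(\mathcal Z,\{f<-T\};\mathbb Q)\cong H_{2j}(\mathbb{CP}^l;\mathbb Q)=\mathbb Q.$$
Let $c(f)$ be the infimum of those $c$ for which $H_\nu(\{f<c\},\{f<-T\};\mathbb Q)$ maps onto this group. The isotopy also shows that $c(f_\tau)$ is Lipschitz, with constant $\sup|g\,\partial_\tau f_\tau|$.

Call a critical point of $f$ *selected* if its value is $c(f)$ and
$$\operatorname{index}\le\nu\le\operatorname{index}+\operatorname{nullity}.\tag{9}$$
If $f$ is Morse, selected points exist by Morse theory. Suppose $f_{\tau_0}$ is Morse. For $\tau$ near $\tau_0$, the value $c(f_\tau)$ lies on one of finitely many smooth branches of critical values of index $\nu$. So if the derivative of $c(f_\tau)$ at $\tau_0$ exists, it equals $\partial_\tau f_\tau$ at a selected point.

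For a general family, embed $\mathbb{CP}^l$ in a Euclidean space and add to $f_\tau$ a small linear function of both factors, independent of $\tau$. By Sard and Fubini, almost every choice makes the function Morse for almost every $\tau$, and at any one prescribed $\tau$. Let the linear function tend to zero and use (8). We conclude that selected points always exist, and that the analogue of (ii) holds.

**Step 2: the approximating functions.** Let $X_n$ be spanned by the harmonic 1-forms and the coexact eigenforms of $*d$ with eigenvalue in $[-n,n]$. Let $W_m$ be spanned by the eigenspinors of $D_0$ with eigenvalue in $[-m,m]$. Write $\pi_n$ and $\pi'_m$ for the $L^2$ projections. Put $D_a^m=\pi_m'D_a|_{W_m}$, and let $j$ be the number of negative eigenvalues of $D_0^m$.

For $0<\epsilon\le1$, define a function on $X_n\times\mathbb P(W_m)$ by
$$f_p(a,[\varphi])=F_p(a,\mu)+\epsilon\mu,\qquad\mu=\langle D_a\varphi,\varphi\rangle_{L^2},\quad\|\varphi\|=1.$$
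The $a$-gradient of $\mu$ is $-\pi_nq(\varphi)$, which is bounded. So Step 1 applies, with $Q=-\frac1{2r}\int a\wedge da-(1-s)\delta\|\theta\|^2$.

At a critical point put $\kappa=\epsilon-(1-s)Kh'(\mu)>0$ and $\psi=\sqrt{r\kappa}\,\varphi$. The critical point equations are
$$*da=\pi_n\big(z-q(\psi)\big),\qquad D^m_a\psi=\mu\psi,\qquad\text{where }z=*(r\omega'-N\omega).\tag{10}$$

In this step and the next, bounds may depend on $N$, $\delta$ and $\mathcal B$. The norm $\|\psi\|^2=r\kappa$ is bounded independently of $n,m,\epsilon$. The harmonic part of (10) then bounds $\theta$, so $z$ is bounded in $C^\infty$. Hence $\|a\|\le A_n$, with $A_n$ independent of $m$ and $\epsilon$.

If $|\mu|\le1$, the equation $D_0\psi=\mu\psi+\pi_m'\sigma(a)\psi$ bounds $\|\psi\|_{H^2}$ in terms of $n$. Then $(D_a-\mu)\psi=-(1-\pi_m')\sigma(a)\psi$ tends to zero in $H^1$ as $m\to\infty$. If $|\mu|>1$, then $\|\psi\|^2=r\epsilon$.

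Let $\bar\mu$ be the point of $[-1,1]$ nearest to $\mu$. We can therefore choose first $m=m(n)\ge n$ large, and then $\epsilon=\epsilon(n)\le1/n$ small, so that at every critical point and for every $p$,
$$\|(D_a-\bar\mu)\psi\|_{H^1}\le\tfrac1n,\qquad|\epsilon\mu|\le\tfrac1n,\qquad\|\sigma(a)-\pi'_m\sigma(a)\pi'_m\|_{H^1\to L^2}\le\tfrac1n.\tag{11}$$
Let $c_n(p)$ be the resulting min-max value.

**Step 3: compactness.** Consider critical points with $n\to\infty$ and $p_n\to p$. Since $*da\in X_n$, (10) gives $\langle*da,q(\psi)\rangle_{L^2}=\langle*da,z\rangle_{L^2}-\|da\|^2$. The Weitzenböck formula then reads
$$\|\nabla_a\psi\|^2+\|da\|^2=\|D_a\psi\|^2+\langle*da,z\rangle_{L^2}+\int\big(N\langle\lambda,q(\psi)\rangle-\tfrac14\mathrm{scal}\,|\psi|^2\big).$$
So $a$ is bounded in $H^1\subset L^6$, and $\psi$ is bounded in $L^6$ by Kato's inequality. By (11), $D_0\psi$ is bounded in $L^3$. Thus $\psi$ is bounded in $L^{12}$, so $D_0\psi$ is bounded in $L^4$ and $\psi$ in $W^{1,4}$. Then $q(\psi)$ is bounded in $H^1$, and (10) bounds $a$ in $H^2$.

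Along a subsequence, $a$ converges in $H^1\cap C^0$, $\psi$ converges in $C^0$, and $\bar\mu$ converges. The limit satisfies the Dirac equation and the coclosed part of the curvature equation. The remaining part holds because $d^*q(\psi)=0$. By elliptic regularity the limit is a smooth solution at $p$. The values of $f_p$ and of its $p$-derivatives converge to those of $F_p$.

By Step 1, the $c_n$ are therefore uniformly bounded and uniformly Lipschitz. Pass to a subsequence converging uniformly to a function $c$. Call a solution at $p$ *selected* if it is a subsequential limit of selected critical points at $p$. Such solutions exist and have $F_p=c(p)$. Property (ii) follows from (8).

**Step 4: the index.** It remains to prove (7). Near a selected critical point use the chart $(a+\dot a,[\varphi+\zeta/\sqrt{r\kappa}])$ with $\zeta\perp\varphi$. The quadratic Taylor term of $rf_p$ is
$$-\tfrac12\int\dot a\wedge d\dot a+\langle(D_a^m-\mu)\zeta,\zeta\rangle_{L^2}-2\operatorname{Re}\langle\sigma(\dot a)\psi,\zeta\rangle_{L^2},\tag{12}$$
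plus a form of rank at most $b_1(Y)+k+2$ coming from $\|\theta\|^2$, $P_t$ and $h''$.

Put $E=1+\|\psi\|_\infty$. The last term of (12) is at most $E(\|\dot a\|^2+\|\zeta\|^2)$ in absolute value. So (12) is negative definite on the sum of the spectral subspaces $\{*d>2E\}$ and $\{D_a^m<\mu-E\}$. It is positive definite on the sum of $\{*d<-2E\}$ and $\{D^m_a>\mu+E\}$.

By Weyl's law, $*d$ has at most $CE^3$ eigenvalues in $[-2E,2E]$ on coclosed forms. The index of $Q$ is $b_1(Y)$ plus the number of positive eigenvalues of $*d$ on $X_n$. Hence (9) gives
$$\#\{\text{eigenvalues of }D_a^m\text{ that are}<\mu-E\}-j\le CE^3,$$
$$\#\{\text{eigenvalues of }D_a^m\text{ that are}\le\mu+E\}-j\ge-CE^3.$$

For $|x|<m$, the number of eigenvalues of $D_a^m$ below $x$, minus $j$, is the net downward spectral flow of the path $D_0-\tau\pi'_m\sigma(a)\pi_m'-\tau x$ on all spinors. By (11), these paths converge uniformly, as operators $H^1\to L^2$, to the path defining $\mathrm{sf}(a,x)$ for the limit solution. They all start at $D_0$. So the spectral flows agree for large $n$, provided $x$ is not an eigenvalue of the limit $D_a$.

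Now let $\mu$ and $E$ refer to the limit solution. If $\mu>-1$, choose such an $x$ in $(-E-3,-E-2)$; then $\mathrm{sf}(a,x)\le CE^3$. If $\mu<1$, choose $x$ in $(E+2,E+3)$; then $\mathrm{sf}(a,x)\ge-CE^3$. By Lemma 4, $E\le C\rho^{1/2}$. Lemma 5 now gives (7). ∎

## 4. The min-max value for large $r$

We first fix $r_0=\varepsilon_0N$. If $\omega$ is not exact, take $\varepsilon_0=\frac12$. If $\omega$ is exact, a solution with $y\le1$ has $|B|\le Cr$ by Lemma 4. Since $a'+N\alpha$ is the coexact primitive of $B$,
$$cs(a)=\tfrac12\int(a'+N\alpha)\wedge B-\tfrac12N^2\mathcal H\le Cr^2-\tfrac12N^2\mathcal H.$$
In this case fix $\varepsilon_0\le\frac12$, independent of $N$, so that
$$r=r_0\text{ and }y\le1\quad\Longrightarrow\quad cs(a)\le-\tfrac14N^2\mathcal H.\tag{13}$$
Write $\widetilde M=M+N$, so that $\|da\|_{L^1}\le C\widetilde M$.

**Proposition 9.** *Let $t_0$ be sufficiently small, and let $N$ be sufficiently large depending on $t_0$. For every $R>N$ one can choose $\delta$ and $K_*$ so that $c_R(t):=c(R,0,t,K_*)$ satisfies*
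$$|c_R(t)-P_t(0)|\le Ct_0^2N\qquad(|t|\le t_0).$$
*Moreover, every selected solution at $(R,0,t,K_*)$ has $y\le1/R$ and $\widetilde M\le4e_0(a)+CN$.*

The point is that these bounds are uniform in $R$.

*Proof.* We choose $t_0$, $N$, $R$, $\delta$, $K_*$ in that order, with $\delta$ small and $K_*$ large.

**Step 1: solutions with $\psi=0$.** Here $a$ is a critical point of $G_p$. The function $G_p-se_0-P_t$ is a quadratic polynomial. Its unique critical point and its critical value are
$$a_*=(r-N)\alpha+\frac{1-N/r}{2(1-s)\delta}*\omega_h,\qquad g_*=\frac{(r-N)^2}{2r}\mathcal H+\frac{(1-N/r)^2}{4(1-s)\delta}\|\omega_h\|^2.$$
We have $a=a_*+r\gamma'$, where $\gamma'$ is the coexact part of $s\lambda+\gamma_t(a)$. Hence $|da|\le C(|r-N|+t_0r)$ and
$$|G_p(a)-g_*-P_t(0)|\le Ct_0|r-N|+Ct_0^2r.\tag{14}$$

There is a constant $c_0>0$ with $g_*\ge c_0(r-N)^2/r$ on $[r_0,R]$. In the exact case take $c_0=\mathcal H/2$. Otherwise $c_0=1$ works once $\delta$ is small. By (14),
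$$G_p(a)\ge P_t(0)+\frac{c_0(r-N)^2}{2r}-Ct_0^2r.$$
Treating $r\le2N$ and $r\ge2N$ separately, we get for small $t_0$
$$G_p(a)\ge m_t:=P_t(0)-C_1t_0^2N.\tag{15}$$
We may assume $|m_t|\le N/2$. By (14), $G_p(a)$ is also bounded above independently of $K$. We choose $K_*$ so large that
$$K=K_*\text{ and }\mu=-1\quad\Longrightarrow\quad F<-N.\tag{16}$$

**Step 2: the harmonic part.** Since $cs(a)=cs(a')+N\ell(\theta)$,
$$F=\Big(1-\frac Nr\Big)\ell(\theta)+\Big[\ell(a')-\frac{cs(a')}r+se_0(a)+P_t(a)\Big]-(1-s)V.\tag{17}$$
Call a selected solution *good* if either $r\ge N$ and $\mu>-1$, or $r\le N$ and $\mu<1$.

By Lemma 4, $|da|\le C\rho$. So $cs(a')$ and the bracket in (17) are $O(\rho^2)$. The first term of (17) equals $(\frac1N-\frac1r)(cs(a)-cs(a'))$. For a good solution it is at most $C\rho^2$, by (7). Also $\rho^2\le2R^2(1+y^2)$ and $(1-s)V\ge y^2/2\delta$. So for small $\delta$, good solutions satisfy
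$$F\le C_2R^2-\frac{y^2}{4\delta}.\tag{18}$$
Take $\delta$ so small that every good solution with $F\ge-N$ has $y\le1/R$. For such a solution $|\omega'-\omega|\le\frac12$ and $\rho\le Cr$. Since $\int\lambda\wedge B=e_0(a)+N\operatorname{vol}(Y)$, Lemma 6 gives
$$\widetilde M\le4e_0(a)+CN.\tag{19}$$

**Step 3: the collar derivative dominates the Chern–Simons term.** We claim that a good solution with $|F|\le N$ satisfies
$$\begin{aligned}\mu>-1\ &\Longrightarrow\ \phantom{-}cs(a)\le r^{7/8}\big(C_3\,\partial_sF+CN\big),\\ \mu<1\ &\Longrightarrow\ -cs(a)\le r^{7/8}\big(C_3\,\partial_sF+CN\big).\end{aligned}\tag{20}$$
By (6) and (19), it suffices to prove these with right side $Cr^{7/8}(\widetilde M+4V)$. If $\widetilde M\ge r^{5/8}$, this follows from (7).

Suppose instead that $\widetilde M<r^{5/8}$. Then $N<r^{5/8}$, so $N/r\le\frac12$. The operator $da\mapsto a'$ has integral kernel $O(\mathrm{dist}^{-2})$. Hence $\|a'\|_{L^1}\le C\widetilde M$, and $|a'|\le C(lr+l^{-2}\widetilde M)$ for every $l>0$. Taking $l^3=\widetilde M/r$ gives
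$$|cs(a')|\le Cr^{2/3}\widetilde M^{4/3}\le Cr^{7/8}\widetilde M.\tag{21}$$
The bracket in (17) is therefore $O(\widetilde M)$. Since $|F|\le N$, (17) gives $|\ell(\theta)|\le C(\widetilde M+V)$. Thus $N|\ell(\theta)|\le Cr^{5/8}(\widetilde M+V)$. Together with (21), this proves (20).

Now define two paths through the collar,
$$s_\pm(r)=\pm8C_3\big(r^{-1/8}-R^{-1/8}\big),\qquad r_0\le r\le R.$$
They end at $s=0$, and they stay in $[-t_0,t_0]$ when $N$ is large. Along them, the derivative of $F$ with respect to the path parameter is
$$\frac{cs(a)}{r^2}\mp C_3r^{-9/8}\,\partial_sF.\tag{22}$$

**Step 4: the upper bound.** At $(N,s_+(N),t,0)$ every solution has $\psi=0$, and $g_*=0$. By (14), $c\le P_t(0)+Ct_0^2N$ there. Since $\partial_KF\le0$, Proposition 8(ii) gives the same bound at $K=K_*$.

Now follow $c(r)=c(r,s_+(r),t,K_*)$ for $N\le r\le R$. Wherever $|c(r)|\le N$, all selected solutions have $\mu>-1$ by (16), so they are good. By (20), (22) and Proposition 8(ii), $c'(r)\le CNr^{-9/8}$ at almost every such $r$. The integral of this bound over $[N,\infty)$ is $O(N^{7/8})$. So $c(r)$ never reaches $N$, and
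$$c_R(t)\le P_t(0)+Ct_0^2N+CN^{7/8}.$$

**Step 5: the lower bound.** We first show that $c(r_0,s_-(r_0),t,K_*)\ge m_t$. Vary $K$ from $0$ to $K_*$, with the other parameters fixed. Let $g_1\ge m_t$ be the infimum of the critical values of $G_p$. It does not depend on $K$. At $K=0$ we have $c\ge g_1$. For every $K$, a solution with $\mu=1$ has $F\ge g_1$.

A selected solution with $\mu<1$ is good, and its value is at most $g_1-1$:

- If $\omega$ is not exact, (14) shows that $g_1\to\infty$ as $\delta\to0$, while $F\le C_2R^2$ by (18).
- If $\omega$ is exact, (13) and (7) force $y>1$ for large $N$. By Step 2, $F<-N\le g_1-1$.

So the continuous function $K\mapsto c$ avoids the interval $(g_1-1,g_1)$, and it stays at least $g_1$.

Now follow $c(r)=c(r,s_-(r),t,K_*)$ for $r_0\le r\le R$. Wherever $-N\le c(r)<m_t$, all selected solutions have $|\mu|<1$ by (15) and (16), so they are good. By (20) and (22), $c'(r)\ge-CNr^{-9/8}$ at almost every such $r$. So $c(r)$ never reaches $-N$, and
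$$c_R(t)\ge m_t-CN^{7/8}.$$

For large $N$ we have $N^{7/8}\le t_0^2N$, which gives the asserted estimate. In particular $|c_R(t)|\le N$. By (16) the selected solutions at $(R,0,t,K_*)$ are good, and Step 2 gives the last assertion. ∎

## 5. Proofs of the theorems

### Proof of Theorem 1

We first arrange (1). Multiply $\omega$ by a positive constant to make $[\omega]/2\pi$ integral. If $\omega$ is exact and $\mathcal H=0$, replace $\omega$ by $\omega+x\,d\beta_0$ for a tiny $x\ne0$; the derivative of $\mathcal H$ in $x$ is $2\int\beta_0\wedge\omega\neq0$. If $\omega$ is exact and $\mathcal H<0$, reverse the orientation of $Y$ and replace $\beta_0$ by $-\beta_0$. Reversing orientation changes the sign of $\mathcal H$, of characteristic currents and of $\int\beta\wedge\omega$, so the statement is unaffected.

Take $\lambda=\beta_0$ and assume $\varepsilon<1$. Use perturbation (I), with $\chi(0)=1$ and $\chi$ supported in $(-\varepsilon/2,\varepsilon/2)^{k+1}$. Choose $t_0$ so small that $t_0\sup|\partial_i\chi|<\varepsilon$ for all $i$, and so that Proposition 9 gives
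$$c_R(t_0)-c_R(0)\ge t_0N-2Ct_0^2N>0.$$
Fix a large $N$. By Proposition 8(ii), for each $R>N$ there are $t\in(0,t_0)$ and a selected solution at $(R,0,t,K_*)$ with
$$\partial_tF=N\chi(e(a)/N)>0.$$
Hence $|e_i(a)|\le\varepsilon N/2$ for all $i$. Equivalently,
$$\Big|\frac1N\int\beta_i\wedge B-\int\beta_i\wedge\omega\Big|\le\frac\varepsilon2.$$
By Proposition 9, this solution has $M\le CN$ and $y\le1/R$.

Let $R\to\infty$. By (5), along a subsequence $\omega'$ converges to $\omega+\sum x_i\,d\beta_i$ with $|x_i|<\varepsilon$. Lemma 7 gives a characteristic current $\Gamma'$ of this form with
$$\Big|\frac1N\Gamma'(\beta_i)-\int\beta_i\wedge\omega\Big|\le\frac\varepsilon2+CN^{-1/2}.$$
If $N$ was chosen large enough, $\Gamma=\Gamma'/N$ is the required current. ∎

### Proof of Theorem 2

Call a closed characteristic *nondegenerate* if $1$ is not an eigenvalue of its linearized return map. Such a characteristic persists under small perturbations of the 2-form.

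In Theorem 1 we can make all components of $\Gamma$ nondegenerate by a further, arbitrarily small, exact perturbation. Near a point of a component choose coordinates $(\tau,z_1,z_2)$, away from the other components, in which the 2-form is $dz_1\wedge dz_2$ and the component is $\{z=0\}$. Add $d(f\,d\tau)$, with $f$ compactly supported and equal to a $\tau$-dependent quadratic form in $z$ near $z=0$. This keeps the characteristic, and it can multiply the linearized return map by any element of $SL_2(\mathbb R)$ near the identity.

**(c)** The map $X\mapsto\iota_X\mathrm{vol}$ identifies the vector fields in question with Hamiltonian structures. These form a Baire space. Fix a $C^0$-dense sequence of 1-forms $\beta_1,\beta_2,\dots$. Let $\mathcal O_k$ be the set of $\omega$ that have a characteristic current $\Gamma$, with nondegenerate components, such that
$$\Big|\Gamma(\beta_i)-\int\beta_i\wedge\omega\Big|<\frac1k\qquad(1\le i\le k).$$
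This set is open. It is dense by Theorem 1, since rational structures are dense. If $\omega\in\bigcap_k\mathcal O_k$, then some $\beta_i$ is a framing, so the corresponding currents have bounded weighted length. They therefore converge to $\omega$ on every 1-form.

**(a)** Hypersurfaces near a given $Y$ are graphs over $Y$. So they form a Baire space, on which rationality is locally constant. Define open sets $\mathcal O_k$ of hypersurfaces as above, using a sequence of 1-forms on $W$ that is dense for locally uniform convergence.

To prove that $\mathcal O_k$ is dense, apply Theorem 1 to $\omega=\Omega|_Y$ and make the resulting current $\Gamma$ nondegenerate. It is a characteristic current of $\omega+d\gamma$, with $\gamma$ arbitrarily $C^\infty$-small. Extend $\gamma$ to a small form $\tilde\gamma$ supported in a fixed collar of $Y$. Moser's argument gives a diffeomorphism $\phi$, supported in the collar and $C^\infty$-close to the identity, with $\phi^*\Omega=\Omega+d\tilde\gamma$.

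Then $\phi(\Gamma)$ is a characteristic current of $\phi(Y)$. Its weighted length is bounded, because a framing is among the test forms. So $\phi(Y)\in\mathcal O_k$ when the perturbation and the error in Theorem 1 are small enough. Conclude as in (c).

**(b)** The argument works in the compact-open and in the Whitney $C^\infty$ topology. Let $U$ run through a countable basis of open sets of $W$. Let $\mathcal A_U$ be the open set of Hamiltonians having a compact regular level component that meets $U$. Let $\mathcal P_U\subset\mathcal A_U$ be the open subset where such a component has a nondegenerate closed characteristic meeting $U$.

Apply the construction in (a), including a test form supported in $U$ that pairs nontrivially with $\omega$. Replacing $H$ by $H\circ\phi^{-1}$ shows that $\mathcal P_U$ is dense in $\mathcal A_U$. The sets $\mathcal P_U\cup(C^\infty(W)\setminus\overline{\mathcal A_U})$ are therefore open and dense. Their intersection is the required residual set. If $W$ is closed, a generic $H$ is also Morse, and then its regular levels are dense in $W$. ∎

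### Proof of Theorem 3

The statement is local in $t$. In the exact case, $\mathcal H(\omega_t)$ has derivative $2\int\dot\gamma_t\wedge\omega_t\ne0$. So it vanishes for at most one $t$, which we discard. Recentre, rescale, and if necessary reverse the orientation of $Y$ and the direction of $t$. We may then assume that $\gamma_0=0$, that $\omega=\omega_0$ satisfies (1), and that $\lambda=\dot\gamma_0$ is a framing.

Use perturbation (II) and Proposition 9, with $t_0$ small and $N$ large. Selected solutions at $(R,0,t,K_*)$ satisfy
$$\partial_tF=\int\dot\gamma_t\wedge da\ \ge\ e_0(a)-Ct_0\widetilde M\ \ge\ \tfrac18\widetilde M-CN.$$
We now use Struwe's monotonicity trick [St]. The functions $c_R'+CN$ are nonnegative. Their integrals over $[-t_0,t_0]$ are bounded independently of the integer $R$. By Fatou's lemma, $\liminf_Rc_R'(t)<\infty$ for almost every $t$. By Proposition 8(ii), for almost every $t$ there is then a sequence of selected solutions with $R\to\infty$, $\omega'\to\omega_t$ and $M\to M_\infty<\infty$.

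Suppose that $\omega_t$ has no closed characteristic. Lemmas 6 and 7 give $M_\infty\le C\sqrt{M_\infty}+C$. So $M_\infty\le C$, independently of $N$.

If $\omega$ is not exact, this contradicts $\int*\omega_h\wedge B=N\|\omega_h\|^2$ for large $N$.

If $\omega$ is exact, then $\ell(a)=\int\alpha\wedge B-N\mathcal H$. Also $cs(a)/R\to0$ by (21), and $|P_t(a)|\le Ct_0\widetilde M$. Along the sequence we get
$$\limsup c_R(t)\le C-N\mathcal H+Ct_0N.$$
For small $t_0$ and large $N$, this contradicts $c_R(t)\ge-Ct_0^2N$.

Finally, near a compact regular level component of $H$, choose a product neighbourhood in which $H=t$. Write $\Omega=\omega_t+dt\wedge\lambda_t$. Closedness gives $\dot\omega_t=d\lambda_t$, and nondegeneracy gives $\lambda_t\wedge\omega_t\ne0$. So the first assertion applies with $\dot\gamma_t=\lambda_t$. Countably many such neighbourhoods cover all compact regular level components. ∎
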